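\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\MM{\mathcal{M}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Symplectic homology and exotic homotopy groups]{Symplectic homology and exotic homotopy groups \\ of the space of contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the parametric $h$-principle for contact structures fails in every degree $k\ge 2$ and every dimension at least $5$, already on spheres. Any Liouville fillable contact structure can be changed in a ball, keeping its homotopy class and its fillability, so that each higher homotopy group of the space of contact structures has a subgroup of infinite rank that vanishes among almost contact structures. From dimension $17$ on, these subgroups can be made to contain every countable abelian group.
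\end{abstract}

\maketitle

\section{Introduction}

Let $\Xi(M)$ be the space of cooriented contact structures on a closed connected manifold $M$. Geiges and Gonzalo \cite{GG} found loops of infinite order in $\Xi(M)$ when $M$ is a $T^2$-bundle over $S^1$. Bourgeois \cite{B} then approached the groups $\pi_k(\Xi(M),\xi)$ through families of holomorphic cylinders. His method applies in higher dimensions, and it produced classes of infinite order in higher degrees for certain unit cotangent bundles.

A contact structure determines an almost contact structure, that is, a cooriented hyperplane field with a conformal symplectic structure. These form a space of sections $\Xi^{f}(M)$, which is accessible to algebraic topology. By the $h$-principle of Borman, Eliashberg and Murphy \cite{BEM}, the inclusion $\Xi(M)\to\Xi^f(M)$ becomes a weak homotopy equivalence once an overtwisted disc is fixed. It is therefore natural to ask how large the groups of \emph{exotic} classes
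$$
\EE_k(M,\xi)=\ker\big(\pi_k(\Xi(M),\xi)\to\pi_k(\Xi^f(M),\xi)\big)
$$
can be.

In dimension $3$, exotic loops appear in the work of Vogel \cite{Vo} and of Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM}. In higher dimensions, Massot and Niederkr\"uger \cite{MN} and Gironella \cite{Gi} found smoothly trivial contact mapping classes, and hence noncontractible loops in $\Xi(M)$. Higher homotopy groups of $\Xi(M)$ and of the contactomorphism group $\Cont(M,\xi)$ were also studied in \cite{CS,FG,Ta}, by topological means. None of these works exhibits a nonzero element of $\EE_k$ with $k\ge2$ in dimension at least $5$.

Our first result shows that all these groups can be large at the same time.

\begin{theorem}\label{thm:rank}
Let $(M,\xi)$ be a Liouville fillable contact manifold of dimension $2n-1\ge5$. There is a Liouville fillable contact structure $\xi'$, equal to $\xi$ outside a ball and homotopic to $\xi$ in $\Xi^f(M)$, such that $\EE_k(M,\xi')$ has infinite rank for every $k\ge2$.

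More precisely, there is a based map from an infinite wedge of $2$-spheres to $(\Xi(M),\xi')$ that is null-homotopic in $\Xi^f(M)$ and injective on all rational homotopy groups. If $\xi$ is Stein fillable, then so is $\xi'$.
\end{theorem}

The groups $\EE_k$ are countable, and abelian for $k\ge2$. In large dimensions their subgroups obey no other restriction.

\begin{theorem}\label{thm:univ}
If $2n-1\ge17$, there is a contact structure $\xi'$ as in the first part of Theorem \ref{thm:rank} such that, for every $k\ge2$, the group $\EE_k(M,\xi')$ contains every countable abelian group. It is Stein fillable if $\xi$ is.
\end{theorem}

Both theorems apply to $M=S^{2n-1}$. We detect our classes in $\pi_{k-1}(\Cont(M,\xi'))$, so they are not induced by spheres of diffeomorphisms. In particular the kernel of $\pi_{k-1}(\Cont(M,\xi'))\to\pi_{k-1}(\Diff(M))$ also has infinite rank, or contains every countable abelian group, respectively.

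The detection uses a Lagrangian submanifold $Q$ in a filling of $\xi'$. We start from families of diffeomorphisms of $Q$ that extend to the filling. If such a family is trivial on the contact boundary, then it has a compactly supported extension. Compactly supported families act on the Floer homology of a single Hamiltonian, which is finitely generated. We contradict this finiteness by a computation in the free loop space of $Q$.

The operators used here are Hamiltonian analogues of the morphisms $\eta_k$ of \cite{B}; see also \cite{Hu}. Our diffeomorphisms slide a connected summand of $Q$, in the spirit of McCullough's infinitely generated homotopy groups of self-equivalences of connected sums \cite{McC}. Killing the topology of $T^*Q$ by handles that do not affect symplectic homology is an idea from \cite{Se,EGL}.

We end this introduction with our conventions for symplectic homology \cite{V,CO}. Let $(X,\lambda)$ be a Liouville domain. Its completion is $\widehat X=X\cup([1,\infty)\times\partial X)$, with radial coordinate $r$. We use $1$-periodic Hamiltonians $H$ with nondegenerate orbits and compatible almost complex structures $J$. For large $r$ we require that $dr\circ J=-\lambda$ and that $H=ar+b$, where $a>0$ is not the period of a Reeb orbit. The Hamiltonian vector field is given by $\imath(X_H)d\lambda=-dH$, and the action of a loop $x$ is
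$$
\mathcal A(x)=\int x^*\lambda-\int_0^1H(t,x(t))\,dt .
$$
The Floer complex $CF(H)$ is the free abelian group on the finite set of all $1$-periodic orbits, and its differential lowers the action. Its homology $HF(H)$ is finitely generated. Symplectic homology $SH(X)$ is the direct limit of the groups $HF(H)$ as $a\to\infty$. We do not need a $\ZZ$-grading. Coefficients are integers unless otherwise stated.

\section{Endomorphisms of Floer homology}\label{sec:floer}

In this section $Q$ is a closed connected spin manifold, $\LL Q$ is its free loop space, and $X$ is a Liouville domain containing the disc bundle $D^*Q$ as a Liouville subdomain. In particular $\lambda|_Q=0$.

Fix a regular pair $(H,J)$. A \emph{half-cylinder datum} is a family $(H_\sigma,J_\sigma)$, $\sigma\ge0$, that equals $(H,J)$ for large $\sigma$ and outside a compact subset of $\widehat X$. For an orbit $x$, let $\MM(x)$ be the space of maps $u:[0,\infty)\times S^1\to\widehat X$ with
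$$
\partial_\sigma u+J_\sigma(\partial_tu-X_{H_\sigma})=0,\qquad u(0,\cdot)\in\LL Q,\qquad \lim_{\sigma\to\infty}u(\sigma,\cdot)=x .
$$
Exactness bounds the energy and excludes bubbling, and the maximum principle keeps the solutions in a compact set. So $\MM(x)$ is compact up to the breaking of Floer cylinders. For a generic datum it is a manifold, oriented by means of the spin structure. The evaluation $u\mapsto u(0,\cdot)$ defines a morphism
$$
\Theta_H:HF(H)\to H_*(\LL Q).
$$
This is the construction of \cite{Ab}. As there, we read chains on $\LL Q$ in the Morse complex of a finite-dimensional approximation, by counting intersections with stable manifolds, so that only moduli spaces of dimension $0$ and $1$ occur. The morphisms $\Theta_H$ do not depend on the datum and commute with continuation. They induce $\Theta:SH(X)\to H_*(\LL Q)$.

Call a Weinstein handle \emph{flexible} if it is subcritical or is attached along a loose Legendrian sphere \cite{Mu}. We use two known results.
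\begin{itemize}
\item[(A)] For $X=D^*Q$, the morphism $\Theta$ is an isomorphism \cite{Ab}.
\item[(B)] If $X$ is obtained from a Liouville domain $X'$ by attaching a flexible handle, then Viterbo's transfer morphism $SH(X;\QQ)\to SH(X';\QQ)$ is an isomorphism. The subcritical case is due to Cieliebak \cite{C}; see also \cite{CO}. The loose case follows from the surgery formula \cite[Theorem 5.6]{BEE} and the vanishing of the Legendrian homology of a loose sphere; see also \cite{EGL}.
\end{itemize}

\begin{lemma}\label{lem:onto}
Suppose that $X$ is obtained by attaching flexible handles to the disjoint union of $D^*Q$ and another Liouville domain. Then every class in $H_*(\LL Q)$ has a nonzero multiple in the image of $\Theta_H$, for some $H$.
\end{lemma}

\begin{proof}
By (A) and (B), it suffices to check that $\Theta$ for $X$ is the composition of the transfer to $SH(D^*Q)$ with $\Theta$ for $D^*Q$.

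The transfer is defined with a cofinal family of Hamiltonians of the following kind \cite{V,McL}. The function $H$ is negative on $Q$. Near the boundary of a disc bundle $V$ slightly larger than $D^*Q$ it equals $a|p|+b$ with $b<0$, and $J$ is of contact type there. The orbits in $V$ have positive action, and all other orbits have negative action. The transfer is induced by the projection of $CF(H)$ to its quotient by the orbits of negative action, and this quotient is a Floer complex of $V$.

Take a datum with $H_\sigma=H$, and with $J_\sigma=J$ outside a compact subset of the interior of $V$. The energy of $u\in\MM(x)$ is $\mathcal A(x)+\int_0^1H(t,u(0,t))\,dt$. Hence $\MM(x)$ is empty if $\mathcal A(x)<0$. If $x$ lies in $V$, the part of $u$ outside $V$ is a compact surface with its whole boundary on $\partial V$. It is empty by the integrated maximum principle \cite{AS,CO}. So $\Theta_H$ factors through the quotient, where it is the morphism defined in $V$.
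\end{proof}

A smooth family $\phi_s$, $s\in S^k$, of diffeomorphisms of $Q$ gives a map $S^k\times\LL Q\to\LL Q$. For $a\in H_*(\LL Q)$, let $\phi\cdot a$ be the image of $[S^k]\times a$. All our families have $k\ge1$ and are equal to the identity near the base point of $S^k$. We say that $\phi$ \emph{extends with compact support} if $\phi_s=\Psi_s|_Q$ for such a family $\Psi_s$ of symplectomorphisms of $\widehat X$, supported in a common compact set.

\begin{proposition}\label{prop:finite}
If $\phi$ extends with compact support, then $a\mapsto\phi\cdot a$ preserves the image of $\Theta_H$, for every $H$.
\end{proposition}

\begin{proof}
Put $(H^s,J^s)=\Psi_s^*(H,J)$. This pair equals $(H,J)$ outside a compact set, and $\Psi_s$ identifies its orbits, its Floer cylinders and their orientations with those of $(H,J)$. Choose a generic family $(H^s_\sigma,J^s_\sigma)$, $s\in S^k$, $\sigma\in\RR$, that equals $(H^s,J^s)$ for $\sigma\le-1$, and equals $(H,J)$ for $\sigma\ge1$ and outside a compact set. The slope at infinity is constant, so the maximum principle applies to all equations below.

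Define $\eta:CF(H)\to CF(H)$ by counting rigid pairs $(s,v)$. The coefficient of $y$ in $\eta(x)$ counts those in which $v$ solves the Floer equation of $(H^s_\sigma,J^s_\sigma)$ on $\RR\times S^1$, with limit $x$ at $+\infty$ and limit $\Psi_s^{-1}\circ y$ at $-\infty$. The parameter space has no boundary, and $(H^s,J^s)$ is regular for every $s$. So the one-dimensional moduli spaces have only the usual broken ends, and $\eta$ is a chain map up to sign. We claim that
\begin{equation}\label{eq:main}
\phi\cdot\Theta_H[x]=\pm\,\Theta_H[\eta(x)]
\end{equation}
for every cycle $x$ of fixed parity. This proves the proposition.

Given any family of half-cylinder data parametrized by $S^k$, consider the pairs $(s,u)$ in which $u$ is a half-cylinder for the datum at $s$ with limit $x$. Evaluate them by
$$
(s,u)\longmapsto\phi_s\circ u(0,\cdot)\in\LL Q .
$$
For a cycle $x$ this gives a class in $H_*(\LL Q)$. Any two families of data are homotopic, and a generic homotopy gives a chain homotopy. So the class does not depend on the family. For a constant family, the moduli space is $S^k\times\MM(x)$ and the class is $\phi\cdot\Theta_H[x]$.

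Now pull back a fixed half-cylinder datum by $\Psi_s$, and join it to $(H^s_\sigma,J^s_\sigma)$ by a neck on which the datum is $(H^s,J^s)$. When the length of the neck tends to infinity, compactness and gluing identify the limit of the moduli space with the space of triples $(s,v,u')$. Here $v$ is a cylinder from $x$ to some $\Psi_s^{-1}\circ y$ as above, and $u''=\Psi_s\circ u'$ belongs to $\MM(y)$. This identification respects orientations, because $\phi_s$ is isotopic to the identity and so preserves the spin structure. The evaluation of the triple is
$$
\phi_s\circ u'(0,\cdot)=u''(0,\cdot),
$$
which does not depend on $(s,v)$. A component on which $(s,v)$ is not rigid therefore contributes nothing, since its evaluation factors through a space of smaller dimension. The other components contribute $\pm\Theta_H(\eta(x))$. This gives \eqref{eq:main}.
\end{proof}

The next lemma relates Proposition \ref{prop:finite} to contactomorphisms.

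\begin{lemma}\label{lem:cutoff}
Let $\Phi_s$, $s\in S^k$, be a family of diffeomorphisms of $\widehat X$ preserving $\lambda$ and $Q$, and let $g_s\in\Cont(\partial X)$ be the contactomorphisms that they induce at infinity. If $g$ is trivial in $\pi_k(\Cont(\partial X))$, then $\Phi|_Q$ extends with compact support.
\end{lemma}

\begin{proof}
A based null-homotopy gives contact isotopies from the identity to $g_s$, depending smoothly on $s$. Lift them to Hamiltonian isotopies of the symplectization. Multiply the Hamiltonians by a function of $r$ that vanishes for $r\le2$ and equals $1$ for $r\ge3$. The time-one maps $G_s$ are symplectomorphisms of $\widehat X$ that are the identity on $X$ and agree with $\Phi_s$ for large $r$. Take $\Psi_s=G_s^{-1}\circ\Phi_s$.
\end{proof}

\section{Families of diffeomorphisms of homology spheres}\label{sec:diff}

We now construct $Q$ and the families $\phi$. Let $n\ge3$. A \emph{model} in dimension $n$ consists of the following data.
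\begin{itemize}
\item[(a)] A smooth integral homology $n$-sphere $Z$, and a connected parallelizable open set $U\subset Z$ whose complement is a nonempty compact submanifold of codimension $0$. We require that each component of $Z\setminus U$ has $H_1=0$ or $H_1=\ZZ$, and that the commutator subgroups of the fundamental groups of these components normally generate $\pi_1(Z)$.
\item[(b)] A class $\iota\in\pi_2(U)$, a subgroup $A\subset\pi_2(U)$, a simply connected complex $T$, and a map $\widetilde Z\to S^2\vee T$ from the universal cover. We require that this map sends $\iota$ to the class of $S^2$, and sends $A$ injectively into $\pi_2(T)$.
\end{itemize}

Let $\DD$ be the direct sum of countably many copies of $\QQ\oplus\QQ/\ZZ$. Every countable abelian group embeds in its divisible hull, and hence in $\DD$. The following algebraic fact is proved in the Appendix.

\begin{lemma}\label{lem:acyclic}
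There is a finite acyclic complex $K$ of dimension $4$ with $\DD\subset\pi_2(K)$.
\end{lemma}

\begin{lemma}\label{lem:models}
For $n\ge3$ there is a model in which $A$ is free abelian of infinite rank and $T$ is a wedge of $2$-spheres. For $n\ge9$ there is a model with $A=\DD$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the Poincar\'e homology sphere.

Suppose first that $n\ge4$. Let $N_0$ be the product of $D^{n-3}$ with the complement of an open ball in $\Sigma$. It is acyclic and parallelizable, has handles of index at most $2$, and its universal cover is homotopy equivalent to a wedge of $119$ two-spheres. Let $N_1$ be any compact acyclic parallelizable $n$-manifold with handles of index at most $n-2$. Let $N=N_0\natural N_1$, let $Z$ be the double of $N$, and let $U$ be the interior of one half. The other half is acyclic, and $Z$ is obtained from it by attaching handles of index at least $2$. This gives (a). The folding map sends $Z$ to $N\simeq N_0\vee N_1$. The universal cover of this wedge retracts to $\widetilde N_0\vee\widetilde N_1$, and hence to $S^2\vee\widetilde N_1$. This gives (b), with $T=\widetilde N_1$ and any subgroup $A\subset\pi_2(N_1)$.

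For the first assertion take $N_1=N_0\natural N_0$, whose universal cover is homotopy equivalent to an infinite wedge of $2$-spheres. For the second, let $N_1$ be a regular neighborhood in $\RR^n$ of a simplicial $4$-complex homotopy equivalent to $K$.

Now let $n=3$. Choose a solid torus in $\Sigma\#\Sigma$ whose core $t$ has infinite order in the fundamental group. Form $Z$ by a connected sum with a third copy of $\Sigma$, along a closed ball inside this solid torus. Let $U$ be the interior of the solid torus minus the ball. The components of $Z\setminus U$ are a punctured $\Sigma$ and a knot exterior. The latter has $H_1=\ZZ$, and its commutator subgroup surjects onto the perfect group $\pi_1(\Sigma\#\Sigma)$. This gives (a).

Let $S\subset U$ be a sphere around the ball. The classes $t^i[S]\in\pi_2(U)$, $i\in\ZZ$, are represented by disjoint spheres $S_i\subset\widetilde Z$. Each $S_i$ separates $\widetilde Z$, and both adjacent components of the complement of $\bigcup_jS_j$ have noncompact closure. So there is a proper line that crosses $S_i$ once and misses the other $S_j$. Since $\widetilde Z$ is an open simply connected $3$-manifold, $H_2(\widetilde Z)$ is free, and any basis gives a homotopy equivalence with a wedge of $2$-spheres. Write $H_2(\widetilde Z)=\ZZ[S_0]\oplus H$, where $H$ is the kernel of intersection with the line through $S_0$. This gives $\widetilde Z\simeq S^2\vee T$, and the classes $[S_i]$, $i\ge1$, are independent in $H=\pi_2(T)$. Take $\iota=[S]$, and let $A$ be generated by the $t^i[S]$ with $i\ge1$.
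\end{proof}

Fix a model. We write $\ad\gamma=[\iota,\gamma]$ for the Whitehead product in $\pi_*(U)$. For $k\ge2$, let
$$
h:\pi_k(U)\to\pi_k(Z)=\pi_{k-1}(\Omega\widetilde Z)\to H_{k-1}(\Omega\widetilde Z)
$$
be given by the Hurewicz morphism. If $A$ is free, a basis defines a map $\alpha:\bigvee S^2\to U$.

\begin{lemma}\label{lem:hurewicz}
Let $j\ge0$.
\begin{itemize}
\item[(i)] The morphism $a\mapsto h(\ad^ja)$ is injective on $A$.
\item[(ii)] Suppose that $A$ is free and $T$ is a wedge of $2$-spheres. If $w\in\pi_k(\bigvee S^2)$ has infinite order, then so does $h(\ad^j\alpha_*w)$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove both statements after mapping to $S^2\vee T$. Let $u$ generate $H_1(\Omega S^2)$.

(i) The homotopy fiber of $S^2\vee T\to S^2$ is $F\simeq(\Omega S^2)_+\wedge T$. This fibration has a section, so $\Omega F\to\Omega(S^2\vee T)$ has a left homotopy inverse. When $T=S^2$, the fiber is a wedge of spheres $S^{j+2}$, $j\ge0$, mapped in by the iterated Whitehead products \cite[Section 4.3]{N}. By naturality in $T$, the lift of $\ad^ja$ to $F$ has Hurewicz image
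$$
\pm u^j\otimes a\in H_j(\Omega S^2)\otimes H_2(T)\subset H_{j+2}(F).
$$
This is nonzero if $a\ne0$. The Hurewicz morphism of $F$ factors through $H_{j+1}(\Omega F)$, which proves (i).

(ii) The Pontryagin ring $H_*(\Omega(S^2\vee T);\QQ)$ is the tensor algebra on $\QQ u\oplus H_2(T;\QQ)$, with all generators in degree $1$. The rational Hurewicz morphism of a loop space is injective. So $\alpha_*w$ has a nonzero image $\bar w$ in the subalgebra generated by $A\otimes\QQ$. By Samelson's formula, $\ad^j\alpha_*w$ maps to $\pm[u,[u,\dots[u,\bar w]]]$. In this commutator the term $u^j\bar w$ cannot cancel, because all other terms end with $u$.
\end{proof}

Let $P$ be a homology $n$-sphere with $\pi_1(P)\ne1$, for instance $\Sigma$ or the double of $N_0$. Choose closed discs $D_0$ in the interior of $Z\setminus U$ and $D_1\subset U$, with centers $z_0$ and $z_1$. Connected sums along them give the homology sphere
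$$
Q=P\,\#\,Z\,\#\,P ,
$$
which is spin. The group $\Gamma=\Diff_c(U\setminus D_1)$ acts on both $Z$ and $Q$.

The restriction map from $\Diff_c(U)$ to the space of embeddings $D_1\to U$ is a principal fibration whose fiber is homotopy equivalent to $\Gamma$. This space of embeddings is homotopy equivalent to the frame bundle of $U$. A parallelization of $U$ therefore gives a map $U\to B\Gamma$, and morphisms
$$
\pi_k(U)\to\pi_{k-1}(\Gamma),\qquad\gamma\mapsto[\phi^\gamma].
$$
Up to sign, they send Whitehead products to Samelson products. Concretely, view $\gamma$ as a family $\gamma_s$, $s\in S^{k-1}$, of loops at $z_1$. Then $\phi^\gamma_s$ is the end of an isotopy $\phi_{s,t}$, supported in $U$, that carries $D_1$ around $\gamma_s$.

\begin{lemma}\label{lem:loops}
There are a class $c\in H_0(\LL Q)$ and a morphism $\rho:H_*(\LL Q)\to H_*(\Omega\widetilde Z)$ such that $\rho(\phi^\gamma\cdot c)=h(\gamma)$ for all $\gamma\in\pi_k(U)$, $k\ge2$.
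\end{lemma}

\begin{proof}
Collapsing the two necks gives a map from $Q$ to $Q'=P\vee Z\vee P$, with wedge points $z_0$ and $z_1$. It commutes with any given compact family in $\Gamma$ if the collapse takes place close enough to the necks. So we may work in $Q'$.

Choose a path $\delta$ in $Z$ from $z_0$ to $z_1$, and noncontractible loops $p_0$ and $p_1$ in the two copies of $P$. Let $c$ be the class of the loop $p_0\,\delta\,p_1\,\delta^{-1}$. The diffeomorphism $\phi^\gamma_s$ replaces $\delta$ by $\phi^\gamma_s\circ\delta$ in this formula. The family $\phi^\gamma_s\circ\delta$ is homotopic, with fixed ends, to the family $\delta\,\gamma_s$: follow $\phi_{s,t}\circ\delta$ by $\gamma_s|_{[t,1]}$. It remains to recover the path $\delta$ from the free loop, continuously and up to homotopy.

The universal cover of $Q'$ is a tree of copies of $\widetilde Z$ and $\widetilde P$. The element $g=p_0p_1$ of the free product $\pi_1(Q')$ translates this tree along an axis, and its centralizer is $\langle g\rangle$. The component of $\LL Q'$ containing our loop is therefore $\widetilde\LL/\langle g\rangle$, where
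$$
\widetilde\LL=\{\ell:\RR\to\widetilde Q'\mid\ell(t+1)=g\,\ell(t)\}.
$$
Here $g$ acts on $\widetilde\LL$ by the shift $t\mapsto t+1$. Fix a copy of $\widetilde Z$ that the axis crosses along a lift of $\delta$, from $\tilde z_0$ to $\tilde z_1$. Let $q:\widetilde Q'\to\widetilde Z$ collapse each branch attached to this copy to its attaching point. A compact set meets finitely many pieces of the tree. So for $\ell\in\widetilde\LL$, the path $q\circ\ell$ equals $\tilde z_0$ for $t\ll0$ and $\tilde z_1$ for $t\gg0$, locally uniformly in $\ell$.

A partition of unity on the quotient gives a continuous function $\tau:\widetilde\LL\to\RR$ with $\tau(g\ell)=\tau(\ell)-1$. The path $t\mapsto q(\ell(t+\tau(\ell)))$ is unchanged when $\ell$ is replaced by $g\ell$. Identifying $[-\infty,\infty]$ with $[0,1]$, we obtain a continuous map from $\widetilde\LL/\langle g\rangle$ to the space of paths from $\tilde z_0$ to $\tilde z_1$. We identify the latter with $\Omega\widetilde Z$ by means of $\delta$. Let $\rho$ be the induced morphism, extended by zero on the other components. Our family of loops is sent to a reparametrization of the lifts of $\phi_s^\gamma\circ\delta$, so its class is $h(\gamma)$.
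\end{proof}

\section{Spheres of contact structures}\label{sec:spheres}

In this section we turn the families $\phi^\gamma$ into exotic classes. The first step is to change the boundary $S^*Q$ of $D^*Q$ into a sphere, without touching the part on which $\Gamma$ acts. Let $R\subset Q$ be the complement of $U\setminus D_1$.

\begin{proposition}\label{prop:W}
There is a Weinstein domain $W$ with the following properties.
\begin{itemize}
\item[(i)] It is obtained by attaching flexible handles to the disjoint union of $D^*Q$ and another Weinstein domain. The attaching regions meet $S^*Q$ only over the interior of $R$.
\item[(ii)] Its boundary is diffeomorphic to $S^{2n-1}$, with a contact structure homotopic to the standard one as an almost contact structure.
\end{itemize}
\end{proposition}

\begin{proof}
We first attach smooth handles over which the almost complex structure extends. By (a), and since $\pi_1(P)$ is perfect, each component $R_i$ of $R$ has $H_1=0$ or $\ZZ$, and the commutator subgroups of the groups $\pi_1(R_i)$ normally generate $\pi_1(Q)$. Let $Y_i$ be the part of $S^*Q$ over the interior of $R_i$. Since $n\ge3$, we have $\pi_1(Y_i)=\pi_1(R_i)$.

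Attach $2$-handles along finitely many circles in each $Y_i$ that normally generate its commutator subgroup. Choose the framings and the almost complex structure so that a trivialization of the canonical bundle extends. The result $W_1$ is simply connected. Since $H_1(Q)=H_2(Q)=0$, the group $H_2(W_1)$ has a basis indexed by the handles. Each attaching circle in $Y_i$ bounds a surface in $Y_i$ that misses the other circles. So the corresponding basis element comes from $H_2(Y_i')$, where $Y'_i\subset\partial W_1$ is the result of the surgeries on $Y_i$. As $\pi_1(Y_i')$ is $0$ or $\ZZ$, Hopf's theorem shows that all classes in $H_2(Y'_i)$ are spherical. We can thus represent the basis by disjoint embedded $2$-spheres in the sets $Y'_i$.

The first Chern class vanishes on these spheres. So their normal bundles are trivial, and the almost complex structure extends over $3$-handles attached along them. The result $W_2$ is simply connected, and $Q\to W_2$ is a homology isomorphism.

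Choose an interior point of $R$ over which nothing has been attached. Starting at this point, plumb $W_2$ with copies of $D^*S^n$ along a tree having $Q$ as a leaf. Use the tree $A_2$ if $n$ is odd, and $E_8$ if $n$ is even. This amounts to attaching $n$-handles, and the almost complex structure extends. Since $\chi(Q)=\chi(S^n)$, the result $W_3$ is $(n-1)$-connected with unimodular intersection form. Its handles have index at most $n$, so $\partial W_3$ is simply connected, and hence a homotopy sphere.

By the existence $h$-principle for isotropic embeddings, these handles can be realized one at a time as Weinstein handles, after $C^0$-small isotopies of their attaching spheres. The Legendrian attaching spheres can be taken loose \cite[Chapters 7 and 13]{CE}. So $W_3$ is obtained from $D^*Q$ by flexible handles placed as in (i).

It remains to correct the boundary. The group of homotopy $(2n-1)$-spheres is finite. So a boundary connected sum $W_4$ of copies of $W_3$ has boundary $S^{2n-1}$, with an almost contact class $\theta\in\pi_{2n-1}(SO(2n)/U(n))$. By \cite[Theorem 1.2]{BCS}, an almost contact class on $S^{2n-1}$ contains a Stein fillable contact structure if and only if its bordism class over the $(n-1)$-connected cover of $BU$ vanishes. This bordism class is additive. Hence $-\theta$ is realized by the boundary of a Weinstein domain $W'$. Put $W=W_4\natural W'$, attaching all $1$-handles in accordance with (i) for the first copy of $D^*Q$.
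\end{proof}

The cotangent lift of $\phi\in\Gamma$ preserves the Liouville form and is the identity over a neighborhood of $R$. By (i), it extends by the identity to a diffeomorphism $\widehat\phi$ of $\widehat W$ preserving the Liouville form.

Remove from $\partial W$ a Darboux ball over the interior of $R$. By (ii), what remains is a ball $\Delta\subset\RR^{2n-1}$ with a contact structure $\zeta$ that equals $\xi_{st}$ near $\partial\Delta$. Moreover, there is a path $\zeta_r$, $r\in[0,1]$, of almost contact structures from $\xi_{st}$ to $\zeta$, fixed near $\partial\Delta$. The action of $\widehat\phi$ at infinity gives a morphism of groups
\begin{equation}\label{eq:lift}
\Gamma\to G=\Cont_c(\Delta,\zeta).
\end{equation}

Now let $(M,\xi)$ be a contact manifold of dimension $2n-1$. Translation along the Reeb field in a Darboux chart gives an isotopy of contact embeddings $e_t:(\Delta,\xi_{st})\to(M,\xi)$, $t\in[0,1]$, such that $e_0$ and $e_1$ have disjoint images. Let $\xi'$ be obtained from $\xi$ by inserting $\zeta$ in both $e_0(\Delta)$ and $e_1(\Delta)$. It is homotopic to $\xi$ in $\Xi^f(M)$.

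For $f\in G$, let $f_t\in\Diff(M)$ be $e_tfe_t^{-1}$, extended by the identity. Both $f_0$ and $f_1$ preserve $\xi'$. Hence
$$
\Lambda(f):t\longmapsto(f_t)_*\xi'
$$
is a loop of contact structures based at $\xi'$. The map $\Lambda:G\to\Omega\,\Xi(M)$ induces morphisms $\Lambda_*:\pi_{k-1}(G)\to\pi_k(\Xi(M),\xi')$ for $k\ge2$.

\begin{proposition}\label{prop:formal}
The image of $\Lambda_*$ lies in $\EE_k(M,\xi')$.
\end{proposition}

\begin{proof}
Let $\xi(r_0,r_1)$ be the almost contact structure obtained from $\xi$ by inserting $\zeta_{r_0}$ in $e_0(\Delta)$ and $\zeta_{r_1}$ in $e_1(\Delta)$. Let $\chi(t,r)$ be obtained from $\xi$ by inserting $\zeta_r$ in $e_t(\Delta)$ only. Then $\chi(0,r)=\xi(r,0)$, $\chi(1,r)=\xi(0,r)$ and $\chi(t,0)=\xi$. So these two families fit together to a disc in $\Xi^f(M)$. Its boundary is the loop
$$
\xi'=\xi(1,1)\ \rightsquigarrow\ \xi(1,0)=\chi(0,1)\ \rightsquigarrow\ \chi(1,1)=\xi(0,1)\ \rightsquigarrow\ \xi(1,1).
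$$
Call this loop $\kappa_1(\tau)$, $\tau\in[0,1]$. Let $\kappa_v$, $v\in[0,1]$, be a based homotopy to it from the constant loop $\kappa_0=\xi'$.

Let $t(\tau)$ be $0$ on the first arc, the parameter of $\chi(t,1)$ on the second arc, and $1$ on the third arc. Then $\kappa_1(\tau)$ equals $\zeta$ on $e_{t(\tau)}(\Delta)$, so it is preserved by $f_{t(\tau)}$ for every $f\in G$. Consider the based loops
$$
\tau\longmapsto(f_{t(\tau)})_*\kappa_v(\tau).
$$
For $v=0$ this is a reparametrization of $\Lambda(f)$. For $v=1$ it is $\kappa_1$, which does not depend on $f$. So $\Lambda$ is homotopic to a constant as a map $G\to\Omega\,\Xi^f(M)$.
\end{proof}

Combining $\gamma\mapsto[\phi^\gamma]$, the morphism \eqref{eq:lift} and $\Lambda_*$, we obtain morphisms
$$
\beta:\pi_k(U)\to\EE_k(M,\xi'),\qquad k\ge2 .
$$

By Gray stability, $\psi\mapsto\psi_*\xi'$ is a principal fibration of $\Diff(M)$ over a union of components of $\Xi(M)$, with fiber $\Cont(M,\xi')$. Let $b$ be its classifying map to $B\Cont(M,\xi')$. The two copies of $G$ given by $f\mapsto f_0$ and $f\mapsto f_1$ commute, so they define a map
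$$
\mu:U\times U\to B\Gamma\times B\Gamma\to B\Cont(M,\xi').
$$
The loop $\Lambda(f)$ lifts to the path $f_tf_0^{-1}$, which ends at $f_1f_0^{-1}$. Therefore
\begin{equation}\label{eq:boundary}
b_*\beta(\gamma)=\mu_*(-\gamma,\gamma).
\end{equation}

\section{Exotic homotopy groups}

Suppose now that $(M,\xi)$ bounds a Liouville domain $X_0$. Then $(M,\xi')$ is the contact connected sum $(M,\xi)\,\#\,\partial W\,\#\,\partial W$, and it bounds
$$
X=X_0\,\natural\,W\,\natural\,W .
$$
If $X_0$ is Stein, then $X$ is Weinstein, and $\xi'$ is Stein fillable \cite{CE}. We regard $Q$ as a submanifold of the second copy of $W$, the one corresponding to $e_1$.

\begin{proposition}\label{prop:detect}
There is an integer $m\ge1$ with the following property. If $k\ge2$ and $\gamma',\gamma\in\pi_k(U)$ satisfy $\mu_*(\gamma',\gamma)=0$, then $m\,h(\ad^j\gamma)=0$ for all sufficiently large $j$.
\end{proposition}

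\begin{proof}
Let $c$ and $\rho$ be as in Lemma \ref{lem:loops}. By Proposition \ref{prop:W}(i), Lemma \ref{lem:onto} applies to $X$. So there are $m\ge1$ and $H$ such that $mc$ lies in the image $I$ of $\Theta_H$. The group $\rho(I)$ is finitely generated, so it is contained in $H_{\le d}(\Omega\widetilde Z)$ for some $d$.

Let $\Phi_s$ be the diffeomorphism of $\widehat X$ given by $\widehat{\phi^{\gamma'}_s}$ on the first copy of $\widehat W$, by $\widehat{\phi^\gamma_s}$ on the second, and by the identity elsewhere. At infinity this family induces the class $\mu_*(\gamma',\gamma)=0$. By Lemma \ref{lem:cutoff}, $\phi^\gamma$ extends to a compactly supported family $\Psi_s$, $s\in S^{k-1}$.

Let $\Phi'_{s'}$, $s'\in S^1$, be given by $\widehat{\phi^\iota_{s'}}$ on the second copy of $\widehat W$ and by the identity elsewhere. The commutators
$$
\Phi'_{s'}\,\Psi_s\,(\Phi'_{s'})^{-1}\,\Psi_s^{-1}
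$$
are supported in a common compact set. They are the identity when $s$ or $s'$ is near the base point, so they form a family over $S^1\wedge S^{k-1}=S^k$. Its restriction to $Q$ is the Samelson product of $\phi^\iota$ and $\phi^\gamma$, which represents $\pm[\phi^{\ad\gamma}]$. By induction, each class $[\phi^{\ad^j\gamma}]$ has a representative that extends with compact support.

Proposition \ref{prop:finite} now gives $\phi^{\ad^j\gamma}\cdot mc\in I$. By Lemma \ref{lem:loops}, $m\,h(\ad^j\gamma)$ lies in $\rho(I)$. This class has degree $k-1+j$, so it vanishes as soon as $k-1+j>d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Use the first model of Lemma \ref{lem:models}. Let $a_1,a_2,\dots$ be the basis of $A$ defining $\alpha:\bigvee S^2\to U$, and let $\alpha'$ be the map defined by $-a_1,-a_2,\dots$. Let
$$
\omega:\bigvee S^2\to\Xi(M)
$$
represent $\beta(a_i)$ on the $i$-th sphere. By Proposition \ref{prop:formal}, it is null-homotopic in $\Xi^f(M)$. By \eqref{eq:boundary}, the maps $b\circ\omega$ and $\mu\circ(\alpha',\alpha)$ are homotopic.

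Suppose that $b_*\omega_*w=0$ for some $w\in\pi_k(\bigvee S^2)$. Proposition \ref{prop:detect} gives $m\,h(\ad^j\alpha_*w)=0$ for large $j$. By Lemma \ref{lem:hurewicz}(ii), $w$ has finite order. So $b\circ\omega$, and hence $\omega$, is injective on rational homotopy groups. The rational homotopy of $\bigvee S^2$ is a free graded Lie algebra on infinitely many classes in $\pi_2$. It has infinite dimension in each degree $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Use the second model of Lemma \ref{lem:models}. For $k\ge2$, consider the morphism
$$
\DD\to\EE_k(M,\xi'),\qquad a\mapsto\beta(\ad^{k-2}a).
$$
Suppose that $b_*\beta(\ad^{k-2}a)=0$. By \eqref{eq:boundary} and Proposition \ref{prop:detect}, $h(\ad^j(ma))=0$ for large $j$. By Lemma \ref{lem:hurewicz}(i), $ma=0$.

So the image of $\DD$ in $\EE_k(M,\xi')$, and also its image in $\pi_{k-1}(\Cont(M,\xi'))$, is the quotient of $\DD$ by a subgroup annihilated by $m$. Such a quotient is divisible and has infinite rank. For each prime $p$, its $p$-primary part surjects onto that of $\DD$, by multiplication by $m$, and so is an infinite sum of copies of $\ZZ/p^\infty$. The quotient is therefore isomorphic to $\DD$, which contains every countable abelian group.
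\end{proof}

\begin{remark}
The families $\Lambda(f)$ and their null-homotopies in $\Xi^f(M)$ are supported in a Darboux chart of $\xi$. By \cite{BEM}, all our classes vanish after a connected sum with an overtwisted sphere outside this chart. On the other hand, the proof uses a closed exact Lagrangian submanifold of the filling, so the change from $\xi$ to $\xi'$ is essential to it. It gives no information on the component of the standard contact sphere.
\end{remark}

\section*{Appendix: proof of Lemma \ref{lem:acyclic}}

We use three results from group theory.
\begin{itemize}
\item There is a finitely presented group $E$ whose center $C$ contains every countable abelian group \cite{OH}.
\item A finitely generated, recursively presented group embeds in a finitely presented group \cite{Hi}.
\item A finitely presented group embeds in a finitely presented acyclic group \cite{BDM,Br}.
\end{itemize}

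A word represents a central element of $E$ if and only if its commutators with the generators are trivial. Such words can be enumerated, so $\bar E=E/C$ is recursively presented. Hence $\bar E\times\langle t\rangle$, with $t$ of infinite order, is a subgroup of a finitely presented acyclic group $\Pi$.

The augmentation ideal $I_E$ is a finitely presented $\ZZ E$-module. So $L=\ZZ\bar E\otimes_{\ZZ E}I_E$ is a finitely presented $\ZZ\bar E$-module. Tensoring $0\to I_E\to\ZZ E\to\ZZ\to0$ with $\ZZ\bar E$ shows that $L$ contains
$$
\mathrm{Tor}_1^{\ZZ E}(\ZZ\bar E,\ZZ)=H_1(C)=C\supset\DD .
$$
Let $\partial:F_1\to F_0$ be a finite free presentation of $L[t^{\pm1}]$ over $\ZZ[\bar E\times\langle t\rangle]$, and let $p=t^2-t+1$. Consider the mapping cone of multiplication by $p$,
$$
F_1\xrightarrow{\ (p,\,-\partial)\ }F_1\oplus F_0\xrightarrow{\ \partial+p\ }F_0 .
$$
The cokernel of the last map is $L[t^{\pm1}]/(p)\cong L\oplus L$. Inducing to $\Pi$ gives a complex $C_4\to C_3\to C_2$ of finitely generated free $\ZZ\Pi$-modules with $\DD\subset H_2(C_*)$. Since $p(1)=1$, the complex $\ZZ\otimes_{\ZZ\Pi}C_*$ is the mapping cone of an identity map, so it is acyclic.

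We now realize $C_*$ by cells. The second homology of a finite presentation complex of $\Pi$ is free, and it is spherical because $H_2(\Pi)=0$. Attaching $3$-cells along a basis gives a finite acyclic complex $K_0$ with fundamental group $\Pi$. Wedge $K_0$ with one $2$-sphere for each basis element of $C_2$. The second homotopy group becomes $\pi_2(K_0)\oplus C_2$, so we can attach $3$-cells realizing $C_3\to C_2$. Call the result $K_1$.

The images of the basis elements of $C_4$ are cellular $3$-cycles in $\widetilde K_1$. The Hurewicz morphism $\pi_3\to H_3$ of a simply connected space is onto, so we can attach $4$-cells realizing $C_4\to C_3$. The resulting finite complex $K$ satisfies
$$
C_*(\widetilde K)=C_*(\widetilde K_0)\oplus C_* .
$$
It is therefore acyclic, and $\pi_2(K)=H_2(\widetilde K)$ contains $\DD$. \qed

\begin{thebibliography}{99}

\bibitem{Ab} M. Abouzaid, Symplectic cohomology and Viterbo's theorem, in ``Free loop spaces in geometry and topology'', {\it IRMA Lect. Math. Theor. Phys.} {\bf 24} (2015), 271--485.

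\bibitem{AS} M. Abouzaid, P. Seidel, An open string analogue of Viterbo functoriality, {\it Geom. Topol.} {\bf 14} (2010), 627--718.

\bibitem{BDM} G. Baumslag, E. Dyer, C.F. Miller III, On the integral homology of finitely presented groups, {\it Topology} {\bf 22} (1983), 27--46.

\bibitem{BEM} M.S. Borman, Y. Eliashberg, E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, {\it Acta Math.} {\bf 215} (2015), 281--361.

\bibitem{B} F. Bourgeois, Contact homology and homotopy groups of the space of contact structures, {\it Math. Res. Lett.} {\bf 13} (2006), 71--85.

\bibitem{BEE} F. Bourgeois, T. Ekholm, Y. Eliashberg, Effect of Legendrian surgery, {\it Geom. Topol.} {\bf 16} (2012), 301--389.

\bibitem{BCS} J. Bowden, D. Crowley, A. Stipsicz, The topology of Stein fillable manifolds in high dimensions I, {\it Proc. London Math. Soc.} {\bf 109} (2014), 1363--1401.

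\bibitem{Br} M.R. Bridson, The homology of groups, profinite completions, and echoes of Gilbert Baumslag, in ``Elementary theory of groups and group rings, and related topics'', De Gruyter (2020), 11--28.

\bibitem{CS} R. Casals, O. Sp\'a\v{c}il, Chern--Weil theory and the group of strict contactomorphisms, {\it J. Topol. Anal.} {\bf 8} (2016), 59--87.

\bibitem{C} K. Cieliebak, Handle attaching in symplectic homology and the chord conjecture, {\it J. Eur. Math. Soc.} {\bf 4} (2002), 115--142.

\bibitem{CE} K. Cieliebak, Y. Eliashberg, From Stein to Weinstein and back, {\it AMS Colloquium Publications} {\bf 59}, 2012.

\bibitem{CO} K. Cieliebak, A. Oancea, Symplectic homology and the Eilenberg--Steenrod axioms, {\it Algebr. Geom. Topol.} {\bf 18} (2018), 1953--2130.

\bibitem{EGL} Y. Eliashberg, S. Ganatra, O. Lazarev, Flexible Lagrangians, {\it Int. Math. Res. Not.} {\bf 2020}, 2408--2435.

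\bibitem{FG} E. Fern\'andez, F. Gironella, A remark on the contactomorphism group of overtwisted contact spheres, arXiv:1910.01359.

\bibitem{FM} E. Fern\'andez, J. Mu\~noz-Ech\'aniz, Exotic Dehn twists on sums of two contact 3-manifolds, arXiv:2211.16664.

\bibitem{GG} H. Geiges, J. Gonzalo, On the topology of the space of contact structures on torus bundles, {\it Bull. London Math. Soc.} {\bf 36} (2004), 640--646.

\bibitem{Gi} F. Gironella, Examples of contact mapping classes of infinite order in all dimensions, arXiv:1809.07762.

\bibitem{Hi} G. Higman, Subgroups of finitely presented groups, {\it Proc. Roy. Soc. London Ser. A} {\bf 262} (1961), 455--475.

\bibitem{Hu} M. Hutchings, Floer homology of families I, {\it Algebr. Geom. Topol.} {\bf 8} (2008), 435--492.

\bibitem{MN} P. Massot, K. Niederkr\"uger, Examples of non-trivial contact mapping classes in all dimensions, arXiv:1504.03366.

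\bibitem{McC} D. McCullough, Homotopy groups of the space of self-homotopy-equivalences, {\it Trans. Amer. Math. Soc.} {\bf 264} (1981), 151--163.

\bibitem{McL} M. McLean, Lefschetz fibrations and symplectic homology, {\it Geom. Topol.} {\bf 13} (2009), 1877--1944.

\bibitem{Mu} E. Murphy, Loose Legendrian embeddings in high dimensional contact manifolds, arXiv:1201.2245.

\bibitem{N} J. Neisendorfer, Algebraic methods in unstable homotopy theory, Cambridge University Press, 2010.

\bibitem{OH} A. Ould Houcine, Embeddings in finitely presented groups which preserve the center, {\it J. Algebra} {\bf 307} (2007), 1--23.

\bibitem{Se} P. Seidel, A biased view of symplectic cohomology, in ``Current developments in mathematics 2006'', International Press (2008), 211--253.

\bibitem{Ta} J. Taylor, Relative h-principle and contact geometry, arXiv:2210.03185.

\bibitem{V} C. Viterbo, Functors and computations in Floer homology with applications I, {\it Geom. Funct. Anal.} {\bf 9} (1999), 985--1033.

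\bibitem{Vo} T. Vogel, Non-loose unknots, overtwisted discs, and the contact mapping class group of $S^3$, {\it Geom. Funct. Anal.} {\bf 28} (2018), 228--288.

\end{thebibliography}
\end{document}
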